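# Polynomial hierarchy, connected components and a real Toda theorem without compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toda's theorem says that counting suffices to decide every language in the polynomial hierarchy. Basu and Zell proved an analogue for Blum–Shub–Smale machines over the reals, with the Poincaré polynomial as the counting function. Their theorem covers only a compact variant of the hierarchy, and they asked whether this restriction can be removed. We remove it, and show that much less than the Poincaré polynomial is needed. Every language in the full real polynomial hierarchy is decided by the parity of the number of connected components of one semi-algebraic curve, which is constructed in polynomial time. The same construction shows that two nested rounds of counting points decide the whole hierarchy. For integer inputs, it places the whole hierarchy in one fixed level of the classical counting hierarchy.

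## 1. Introduction and Main Results

### 1.1. History and Background

This paper compares two tasks in algorithmic semi-algebraic geometry: deciding sentences with a bounded number of quantifier blocks, and counting. In discrete complexity theory they are related by the following theorem.

**Theorem 1.1** (Toda [To]). $\mathbf{PH}\subset\mathbf P^{\#\mathbf P}$.

For the real machines of Blum, Shub and Smale [BSS], "counting" has two established meanings. Meer [Me] counts points. Bürgisser and Cucker [BC] developed this theory and raised the question of a real Toda theorem. Basu and Zell count by means of Betti numbers, and they proved the following (the classes are recalled in Section 1.2).

**Theorem 1.2** (Basu–Zell [BZ]). $\mathbf{PH}^c_{\mathbb R}\subset\mathbf P_{\mathbb R}^{\#\mathbf P^\dagger_{\mathbb R}}$.

Their proof eliminates quantifiers by fibered joins and duality. It needs compactness, and it uses Betti numbers in unbounded degree. They left the case of the full hierarchy $\mathbf{PH}_{\mathbb R}$ as an open problem. Later complex and algebraic versions [Ba, BP] also work with compact or proper spaces, and to our knowledge the problem has remained open. Compactness is a known difficulty in the bit model too, where Schaefer and Štefankovič [SS] leave the bounded closed case open beyond the second level.

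More is known when the input has integer coefficients. Sentences with $\omega$ blocks can then be decided in polynomial space [Ren], while connectivity is **PSPACE**-hard [Rei, BC]. This comparison says nothing about real inputs, which have no finite encoding. After work of Andrews, Garg and Schost [AGS] over $\mathbb C$, two recent preprints improved the polynomial space bound. Existential–universal sentences lie in a fixed level of the counting hierarchy [OA], and sentences with $\omega$ blocks lie in level $9\omega+17$ [Mei].

### 1.2. Real counterparts of PH and #P

We work over $\mathbb R$. The class $\mathbf P_{\mathbb R}$ consists of the languages that a real machine decides in polynomial time.

**Definition 1.3.** A language $L$ is in $\mathbf{PH}_{\mathbb R}$ if there are $\omega$ and $T\in\mathbf P_{\mathbb R}$ such that
$$x\in L\iff (Q_1y^1)\cdots(Q_\omega y^\omega)\ (x,y^1,\dots,y^\omega)\in T,$$
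where $Q_j\in\{\exists,\forall\}$ and the $y^j$ are real vectors of polynomial length. For the subclass $\mathbf{PH}^c_{\mathbb R}$, all variables range over spheres and $T$ must be closed.

**Definition 1.4.** Let $S_x=\{y:(x,y)\in S\}$, where $y$ has polynomial length.

1. $\#\mathbf P^\dagger_{\mathbb R}$ consists of the functions $x\mapsto\sum_i b_i(S_x)T^i$ with $S\in\mathbf P_{\mathbb R}$ [BZ].
2. $\#\mathbf P_{\mathbb R}$ consists of the functions $x\mapsto\operatorname{card}S_x\in\mathbb N\cup\{\infty\}$ with $S\in\mathbf P_{\mathbb R}$ [Me].
3. $\#^2\mathbf P_{\mathbb R}$ is defined as in (2), but with $S\in\mathbf P_{\mathbb R}^{\#\mathbf P_{\mathbb R}}$.

The levels of the classical counting hierarchy are $\mathbf C_0\mathbf P=\mathbf P$ and $\mathbf C_{h+1}\mathbf P=\mathbf{PP}^{\mathbf C_h\mathbf P}$. By a *curve* we mean a semi-algebraic set of dimension at most one.

### 1.3. Statements of the main theorems

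**Theorem 1.5** (Real Toda theorem without compactness). *For every $L\in\mathbf{PH}_{\mathbb R}$ there is $C\in\mathbf P_{\mathbb R}$ whose fibers $C_x$ are curves and satisfy*
$$x\in L\iff b_0(C_x)\text{ is odd}.$$
*In particular,*
$$\mathbf{PH}_{\mathbb R}\subset\mathbf P_{\mathbb R}^{\#\mathbf P^\dagger_{\mathbb R}},$$
*with a single oracle call, of whose answer only one bit is used.*

Let $\mathbf{GDP}_\omega$ be the problem of deciding a prenex sentence with real coefficients and $\omega$ quantifier blocks. Neither the ranges of the variables nor the quantifier-free part is restricted. The next theorem strengthens the reduction in [BZ] from the compact version of this problem to the computation of Poincaré polynomials.

**Theorem 1.6.** *For every $\omega$, $\mathbf{GDP}_\omega$ has a deterministic polynomial time many-one reduction to the following problem. Given a curve, described by a quantifier-free formula in polynomials of degree at most two, and two points on it, decide whether they lie in the same connected component.*

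Our construction also gives a Toda theorem for counting points. The obvious argument needs one round of counting for each quantifier block, but two rounds always suffice.

**Theorem 1.7.** $\mathbf{PH}_{\mathbb R}\subset\mathbf P_{\mathbb R}^{\#^2\mathbf P_{\mathbb R}}$.

Finally, we replace the bound $9\omega+17$ by a constant.

**Theorem 1.8.** *There is an absolute constant $h$ such that, for every $\omega$, the restriction of $\mathbf{GDP}_\omega$ to integer coefficients belongs to $\mathbf C_h\mathbf P$.*

**Remark 1.9.** We do not prove $\mathbf{PH}_{\mathbb R}\subset\mathbf P_{\mathbb R}^{\#\mathbf P_{\mathbb R}}$, and we do not compute $h$. In all four theorems the exponent of the running time depends on the number of blocks, as it does in Theorems 1.1 and 1.2.

### 1.4. Summary of the main ideas

#### 1.4.1. Case of one quantifier

Suppose that $f\ge0$ has degree at most $D$ and tends to infinity at infinity. Put $p(Z)=(Z-1)\cdots(Z-D)$ and consider the system
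$$p(\zeta_i)+\tau\,\partial_if(\zeta)=0,\qquad 1\le i\le r.$$
For $\tau=0$ its solutions are the integer points $\{1,\dots,D\}^r$. As $\tau$ goes to infinity along a generic complex ray, the solutions trace disjoint paths. The polynomial $f$ has a real zero exactly when $f(\operatorname{Re}\zeta)\to0$ along one of them.

Each path has a short discrete name, its starting point. We embed the path so that it reaches a prescribed end point exactly when $f(\operatorname{Re}\zeta)\to0$. It then acts as a switch, and an existential quantifier becomes a parallel connection of switches. The names also let us connect all the paths in series, which expresses a universal quantifier.

#### 1.4.2. Case of several quantifiers

There are two further obstacles. First, the variables cannot simply be confined to large balls: the true sentence $\forall x\,\exists y\,(x=0\vee xy=1)$ becomes false under any bound on $y$. We treat a sentence as a game, and after each move we let the opponent choose among $m+1$ magnitudes for the later bounds. A point of $m$-space can be badly placed with respect to at most $m$ of them.

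Second, we need a finite set that contains a nearly optimal move. We show that optimal moves come from critical points of one polynomial of moderate size, an algebraic relative of the fibered join of [BZ]. The case of one quantifier then applies to these critical points.

Several ingredients are classical. Separated infinitesimals are used to pass to compact sets in [GV], and powers of a single small parameter are used in [SS]. The deformation to pure powers belongs to the critical point method [BPR], and the generic ray comes from numerical continuation [MS]. Lemma 2.5 is a form of the Fermat rule of nonsmooth analysis [Cl]. Giving algebraic points short labels in order to count with them is a central idea of [Mei] and [OA]. We use no result of these two preprints as a black box.

Section 2 collects the geometric lemmas. Section 3 constructs the games and the curve, and Section 4 proves the four theorems.

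## 2. Geometric Ingredients

**Notation 2.1.** Put $I=[-1,1]$. The number $\omega$ is fixed and $m$ bounds the size of the input. *Polynomial* size means at most $m^c$ and *exponential* size means at most $2^{m^c}$, with $c$ depending only on $\omega$. A formula is *small* if its number of quantifier blocks is bounded in terms of $\omega$, it has polynomially many variables, and it involves exponentially many polynomials of exponential degree. The words *infinitesimal* and *infinite* refer to comparison with $\mathbb R$.

We use semi-algebraic choice, cell decomposition and the transfer principle freely, together with the following form of quantifier elimination.

**Theorem 2.2** ([BPR, Theorem 14.16]). *A small formula is equivalent to a quantifier-free formula in exponentially many polynomials of exponential degree. These bounds do not depend on the coefficients. If the coefficients are integers of exponential bit length, then so are those of the new formula.*

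### 2.1. Scales

A *scale* over a real closed field $K$ is a tuple $(\rho_1,\dots,\rho_N)$ in an ordered extension of $K$, such that $\rho_1>K$ and $\rho_{i+1}>\rho_i^e$ for all $i$ and all $e\in\mathbb N$.

For nonzero $P\in K[T_1,\dots,T_N]$, the sign of $P(\rho)$ is that of the leading coefficient of $P$ in the lexicographic order with $T_N$ most significant. In particular the $\rho_i$ are algebraically independent over $K$. Each element of the real closure of $K(\rho_1,\dots,\rho_i)$ is bounded by a power of $\rho_i$, so $(\rho_{i+1},\dots,\rho_N)$ is a scale over that field.

**Lemma 2.3.** *Let $\Psi(T_1,\dots,T_N)$ be a small formula with real coefficients. There is an exponential $E$, independent of the coefficients, with the following property. If $\Psi$ holds at a scale over $\mathbb R$, then it holds at $T_i=t^{-E^i}$ for all sufficiently small $t>0$.*

*Proof.* Let $E$ exceed the degrees given by Theorem 2.2. The substitution sends the monomials that occur to distinct powers of $1/t$ and preserves their lexicographic order. So for small $t$ each polynomial has the same sign as at the scale. ∎

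**Lemma 2.4** (Gap lemma). *Let $\rho$ be a scale over $K\supset\mathbb R$, cut into consecutive nonempty segments $\rho^{(0)},\dots,\rho^{(m+1)}$. Let $\Omega$ be the real closure of $K(\rho)$. Let $O_i\subset\Omega$ be the ring of elements bounded in absolute value by a power of the last entry of $\rho^{(i)}$.*

*For every $y\in O_0^m$ there are an index $i\ge1$, a real closed field $K'$ with $K\subset K'\subset O_{i-1}$, and a point $y'\in K'^m$, such that $A(y-y')$ is infinitesimal for every $A\in O_i$.*

*Proof.* Let $K_y$ be the real closure of $K(y)$ in $\Omega$. The $m+2$ rings $O_i\cap K_y$ form a chain of valuation rings of $K_y$ containing $K$. A valuation that is trivial on $K$ has rank at most $\operatorname{trdeg}(K_y/K)\le m$ [EP, §3.4]. So the chain has at most $m+1$ distinct members, and $O_{i-1}\cap K_y=O_i\cap K_y=:O$ for some $i\ge1$.

Let $K'$ be a maximal subfield of $O$ containing $K$. Elements of $K_y$ algebraic over $K'$ are bounded by elements of $K'$, so they lie in $O$. Hence $K'$ is real closed. If the residue of some $a\in O$ were transcendental over $K'$, then $K'(a)\subset O$. So the residue field is an ordered algebraic extension of $K'$, and equals $K'$.

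Choose $y'\in K'^m$ with the same residue as $y$. If a coordinate $\delta$ of $y-y'$ is nonzero, then $1/\delta\in K_y\setminus O$. Thus $1/\delta\notin O_i$, and $|1/\delta|>e|A|$ for all $e\in\mathbb N$ and $A\in O_i$. ∎

### 2.2. Critical points on a cube

A point $z\in I^n$ is *critical* for a polynomial $L$ if $(1-z_i^2)\,\partial_iL(z)=0$ for every $i$. In that case $L(z)$ is a *critical value*. For a polynomial $L(W,U)$, where $W$ is a block of $k$ variables, put
$$L^\sharp(W,\Lambda,U^0,\dots,U^k)=L(W,U^0)+\sum_{i=1}^k\Lambda_i\bigl(L(W,U^i)-L(W,U^0)\bigr).$$

**Lemma 2.5.** *Let $G:I^k\to\mathbb R$ be continuous and semi-algebraic. Suppose that $G(w)$ is a critical value of $L(w,\cdot)$ for every $w\in I^k$. If $G$ attains its minimum or its maximum at $w^*$, then $L^\sharp$ has a critical point with $W$-part $w^*$ and value $G(w^*)$.*

*Proof.* We treat a minimum; the other case is symmetric. Let $J=\{l:|w_l^*|<1\}$. Let $\Xi\subset\mathbb R^J$ be the set of vectors $(\partial_{W_l}L(w^*,u))_{l\in J}$, where $u$ is critical for $L(w^*,\cdot)$ with value $G(w^*)$. This set is nonempty and compact.

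Suppose that $0\notin\operatorname{conv}\Xi$. Then some $e\in\mathbb R^J$ satisfies $e\cdot\xi<0$ for all $\xi\in\Xi$. For small $s>0$, choose semi-algebraically a critical point $u(s)$ of $L(w^*+se,\cdot)$ with value $G(w^*+se)$. For small $s$ the map $u$ is $C^1$, and each of its coordinates is either constant or stays in $(-1,1)$. Hence
$$\tfrac{d}{ds}G(w^*+se)=e\cdot\nabla_WL(w^*+se,u(s)).$$
The limit $u(0^+)$ is critical for $L(w^*,\cdot)$ with value $G(w^*)$. So the derivative has a negative limit, which contradicts minimality.

By Carathéodory's theorem, $0=\sum_{i=0}^k\lambda_i\xi_i$ is a convex combination of vectors coming from points $u^0,\dots,u^k$. Consider the point $(w^*,\lambda_1,\dots,\lambda_k,u^0,\dots,u^k)$. The $\Lambda$-derivatives of $L^\sharp$ vanish there, because all the values $L(w^*,u^i)$ equal $G(w^*)$. The $U^i$-gradient is $\lambda_i\nabla_UL(w^*,u^i)$, and the $W_l$-derivatives vanish for $l\in J$. So the point is critical. ∎

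**Lemma 2.6.** *Let $M(W,U)$ be a polynomial. For all $a\in\mathbb R^k$ outside a semi-algebraic set with empty interior, the critical points of $M-a\cdot W$ have only finitely many $W$-parts.*

*Proof.* Suppose not. Then there are an index $l$, an open box of pairs $(a,s)$, and a $C^2$ semi-algebraic choice of critical points $(w,u)$ of $M-a\cdot W$ with $w_l=s$. Shrink the box so that each coordinate is constant or stays in $(-1,1)$. The function $c=M(w,u)-a\cdot w$ then satisfies $dc=-w\cdot da$. So $\partial c/\partial s=0$ and $\partial c/\partial a_l=-s$, which contradicts the equality of mixed partial derivatives. ∎

### 2.3. Deformation

Let $R$ be a real polynomial in $r$ variables of degree at most $D$, and let $p(Z)=\prod_{e=1}^D(Z-e)$. For $\tau\in\mathbb C$ consider the system
$$p(\zeta_i)+\tau\,\partial_iR(\zeta)=0,\qquad1\le i\le r.\tag{2.1}$$

**Lemma 2.7.**

1. *The system has between $1$ and $D^r$ solutions in $\mathbb C^r$. It has exactly $D^r$ if all of them are nonsingular, and this holds for $\tau=0$ and for all but finitely many $\tau$.*
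2. *Suppose that $R\ge0$ has a compact real zero set. Then each connected component of this set contains a point $z$ whose distance to the solution set of (2.1) tends to $0$ as $|\tau|\to\infty$.*

*Proof.* (1) The leading terms of the equations are the $\zeta_i^D$, so the quotient algebra is free of rank $D^r$ over $\mathbb C[\tau]$. The determinant of multiplication by the Jacobian is a polynomial in $\tau$. It vanishes exactly when some solution is singular, and it is nonzero at $\tau=0$.

(2) Take a compact semi-algebraic neighborhood of the component that contains no other zero of $R$. Let $\tilde p$ be an antiderivative of $p$. For large real $\tau$, the minimum of $\tau R+\sum_i\tilde p(Z_i)$ on this neighborhood is attained in the interior, hence at a solution of (2.1).

Choose a minimizer $z(\tau)$ semi-algebraically. Since $R(z(\tau))=O(1/\tau)$, it converges to a point $z$ of the component. By Puiseux's theorem, $z(\tau)=\varphi(\tau^{-1/q})$ with $\varphi$ holomorphic near $0$. The identities $u^qp(\varphi_i(u))+\partial_iR(\varphi(u))=0$ hold for small $u>0$, and therefore for all small complex $u$. This gives solutions near $z$ for all large complex $\tau$. ∎

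## 3. Semi-algebraic Constructions

Every language in $\mathbf{PH}_{\mathbb R}$, and every problem $\mathbf{GDP}_{\omega'}$, reduces in polynomial time to sentences of the form
$$\Phi=(Q_1Y^1)\cdots(Q_\omega Y^\omega)\ f(Y^1,\dots,Y^\omega)=0.\tag{3.1}$$
Here $\omega$ is fixed, $\deg f\le4$, and each block has $m$ variables [BCSS, Chapter 21]. The reduction costs at most one additional existential block. For $\mathbf{GDP}_{\omega'}$ with integer coefficients it also works in the bit model.

All polynomials below are given by straight-line programs of polynomial length, constructed from $f$ in polynomial time. This format is preserved by a bounded number of differentiations and by determinants of polynomial size.

### 3.1. A compact game

For the induction we allow $f$, and hence $\Phi$, to have free variables $X$.

**Proposition 3.1.** *One can construct a polynomial $g(T,X,W^1,\dots,W^{2\omega})$ and symbols $\operatorname{opt}_j\in\{\min,\max\}$ with the following properties. The degree of $g$ and its number of variables are polynomial, and $g\ge0$ whenever the $T_i$ are positive and the $W$-variables lie in $I$. For every real closed $K\supset\mathbb R$, every $x$ with coordinates in $K$, and every scale $\rho$ over $K$, the value*
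$$G(\rho,x)=\operatorname*{opt_1}_{w^1}\cdots\operatorname*{opt_{2\omega}}_{w^{2\omega}}\ g(\rho,x,w^1,\dots,w^{2\omega})$$
*is infinitesimal if $\Phi(x)$ is true, and infinite if it is false. Here all the $w$-coordinates range over $I$, in the real closure of $K(\rho)$.*

*Proof.* For $\omega=0$ take $g=T_1f(X)^2$.

Otherwise write $\Phi(X)=(Q_1Y)\,\Phi'(X,Y)$, and let $g'$ and $G'$ belong to $\Phi'$. For $c\in I^m$ put
$$\lambda_i(c)=c_i^2\prod_{l<i}(1-c_l^2)\quad(1\le i\le m),\qquad\lambda_{m+1}(c)=\prod_{l\le m}(1-c_l^2).$$
These weights are nonnegative and sum to $1$, and each of them takes the value $1$. Using $m+1$ disjoint copies $T^{(i)},W^{(i)}$ of the $T$- and $W$-variables of $g'$, define
$$g=\sum_{i=1}^{m+1}\lambda_i(C)\,g'\bigl(T^{(i)},X,T_0Z,W^{(i)}\bigr),\qquad T=(T_0,T^{(1)},\dots,T^{(m+1)}).$$
The first two blocks are $Z$ and $C$. They carry $(\min,\max)$ if $Q_1=\exists$, and $(\max,\min)$ if $Q_1=\forall$. The remaining blocks are obtained by merging corresponding blocks of the copies. Each step increases all sizes only polynomially.

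Since the copies share no $W$-variables,
$$G(\rho,x)=\operatorname*{opt_1}_{z\in I^m}\ \operatorname*{opt_2}_{1\le i\le m+1}\ G'(\rho^{(i)},x,\rho_0z).$$
Say that a number *agrees* with a statement if it is infinitesimal when the statement is true and infinite when it is false. We make two observations.

(a) If $y\in K^m$, then $z=y/\rho_0$ lies in the cube. By induction, $G'(\rho^{(i)},x,y)$ agrees with $\Phi'(x,y)$ for every $i$.

(b) Let $z$ be any point of the cube. Apply Lemma 2.4 to $y=\rho_0z$, obtaining $i$, $K'$ and $y'$. Then $\rho^{(i)}$ is a scale over $K'$, so $G'(\rho^{(i)},x,y')$ agrees with $\Phi'(x,y')$. All arguments of $g'$ lie in the convex ring $O_i$. Hence replacing $y'$ by $y$ changes $g'$, and therefore $G'$, by at most $A\|y-y'\|_\infty$ for some $A\in O_i$. This change is infinitesimal, so $G'(\rho^{(i)},x,y)$ also agrees with $\Phi'(x,y')$.

Let $Q_1=\exists$. If $\Phi(x)$ is true, then (a), applied to a witness, shows that $G$ is infinitesimal. If $\Phi(x)$ is false, then it is also false over every $K'$. So (b), applied to an optimal $z$, shows that $G$ is infinite.

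Let $Q_1=\forall$. If $\Phi(x)$ is false, apply (a) to a counterexample. If it is true, apply (b) to an optimal $z$. ∎

### 3.2. A finite game

From now on $\Phi$ is a sentence and $\kappa=2\omega$. After adding dummy variables, every block $W^j$ has $k$ variables. We regard $\rho$ as part of the coefficients of $g$. Let $G_j(w^1,\dots,w^j)$ be the value of the game after $j$ moves, so that $G_\kappa=g$ and $G_0=G$.

Put $L_\kappa=g$ and $L_{j-1}=L_j^\sharp$. Here $\sharp$ is taken with respect to the block $W^j$, and $W^1,\dots,W^{j-1}$ are treated as parameters. By Lemma 2.5 and descending induction, for real coefficients,
$$G_j(w^1,\dots,w^j)\text{ is a critical value of }L_j(w^1,\dots,w^j,\cdot).\tag{3.2}$$
Since $\kappa$ is constant, the $L_j$ have polynomial size and degree.

Let $Z$ denote the variables of $L_{j-1}$ other than $W^1,\dots,W^{j-1}$, listed with $W^j$ first. We pad $Z$ so that its length does not depend on $j$. With slack variables $S$ and a parameter $a^j$, define
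$$R_j(Z,S)=\sum_i\Bigl((1-Z_i^2)\,\partial_{Z_i}(L_{j-1}-a^j\cdot W^j)\Bigr)^2+\sum_i(Z_i^2+S_i^2-1)^2.$$
Its real zero set is compact and projects onto the critical set of $L_{j-1}-a^j\cdot W^j$.

Let $r$ be the number of variables in $(Z,S)$. Let $D$ be a power of two, of polynomial size, with $D\ge\deg R_j$ for all $j$. To a point $\zeta\in\mathbb C^r$ with real part $(z,s)$ we attach the move
$$\pi(\zeta)=\Bigl(\frac{2z_l}{1+z_l^2+s_l^2}\Bigr)_{1\le l\le k}\in I^k.$$
On the real zeros of $R_j$, the map $\pi$ returns the $W^j$-part.

**Definition 3.2.** Given $\gamma\in\mathbb C^\kappa$ and positive parameters $\rho$ and $\sigma^j=(\sigma^j_1,\dots,\sigma^j_{k+1})$, put
$$a^j=(1/\sigma^j_1,\dots,1/\sigma^j_k),\qquad\tau_j=\gamma_j(\sigma^j_{k+1}-1).$$
Let $H_j$ be the system (2.1) in the unknown $\zeta^j$, with $R=R_j$, $\tau=\tau_j$, and $W^l=\pi(\zeta^l)$ for $l<j$.

The *finite game* is the tree whose nodes of depth $j$ are the solutions $(\zeta^1,\dots,\zeta^j)$ of $H_1,\dots,H_j$. A leaf has the value
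$$F=g(\rho,\pi(\zeta^1),\dots,\pi(\zeta^\kappa))\ge0.$$
The value of a node of depth $j-1$ is $\operatorname{opt}_j$ of the values of its children.

**Proposition 3.3.** *There is an exponential $E$ with the following property. Substitute $t^{-E^i}$ for the $i$-th entry of $(\rho,\sigma^1,\dots,\sigma^\kappa)$, and let $V_\gamma(t)$ be the value of the root. If all $\gamma_j\ne0$, then*
$$\lim_{t\to0^+}V_\gamma(t)=\begin{cases}0&\text{if }\Phi\text{ is true},\\ \infty&\text{if }\Phi\text{ is false}.\end{cases}$$

*Proof.* First let the coefficients of $g$ be real, and fix earlier moves $w=(w^1,\dots,w^{j-1})$. We claim that every $a=a^j$ outside a semi-algebraic set with empty interior has the following property.

> $(*)$ For all complex $\tau_j$ of sufficiently large modulus, $H_j$ has a solution $\zeta$ with $|G_j(w,\pi(\zeta))-G_{j-1}(w)|\le3\|a\|_1$.

Take $a\ne0$ as in Lemma 2.6, applied to $M=L_{j-1}$. Let $w^*$ attain $\operatorname{opt}_j$ of $G_j(w,W^j)-a\cdot W^j$ on the cube. Then $G_j(w,w^*)$ is within $2\|a\|_1$ of $G_{j-1}(w)$.

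We have $(L_j-a\cdot W^j)^\sharp=L_{j-1}-a\cdot W^j$. So (3.2) and Lemma 2.5 show that $w^*$ is the $W^j$-part of a real zero of $R_j$. By the choice of $a$, the $W^j$-part is constant on the connected component of this zero. Lemma 2.7(2) and continuity now give $(*)$.

The claim is a first-order statement about the coefficients of $g$ and about $w$. It therefore holds over every real closed field.

Now let $(\rho,\sigma^1,\dots,\sigma^\kappa)$ be a scale over $\mathbb R$, and let $K_j$ be the real closure of $\mathbb R(\rho,\sigma^1,\dots,\sigma^j)$. At a node of depth $j-1$, the earlier moves and the coefficients of $g$ lie in $K_{j-1}$. The coordinates of $a^j$ are algebraically independent over $K_{j-1}$, so $a^j$ avoids the exceptional set and satisfies $(*)$. The threshold in $(*)$ can be taken in the real closure of $K_{j-1}(a^j)$, and $|\tau_j|$ exceeds every element of that field.

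Thus every child of the node gives a move in the cube, and some child gives a move that is optimal up to an infinitesimal. By descending induction, the value of each node differs infinitesimally from the corresponding $G_j$. By Proposition 3.1, the value of the root is infinitesimal if $\Phi$ is true and infinite if $\Phi$ is false.

For real $c>0$, the statements "the root has value $<c$" and "the root has value $>c$" are small formulas in $(\rho,\sigma)$. Indeed, they use one quantifier block for each $\zeta^j$, once the positive denominators have been cleared. The numbers $c$ and $\gamma$ affect only their coefficients. Lemma 2.3 finishes the proof. ∎

We take $E$ to be a power of two, so that the powers of $t$ can be computed by repeated squaring. From now on $t\in(0,1]$. At $t=1$ all $\tau_j$ vanish, and the nodes of depth $j$ are the points of $\{1,\dots,D\}^{rj}$. We call these points *names*.

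**Remark 3.4** (A polynomial variant). We may replace the $l$-th coordinate of $\pi$ by $z_l(3-z_l^2-s_l^2)/2$, provided we discard each child that has $z_l^2+s_l^2>4$ for some $l\le k$. The remaining children still give moves in the cube. The new map still returns the $W^j$-part on the zeros of $R_j$, and points near these zeros are not discarded. The proof above uses nothing else about $\pi$, so Proposition 3.3 also holds for this variant. We need the variant only for Theorem 1.8.

### 3.3. Branches

Fix $\gamma$, and let $J_j$ be the complex Jacobian determinant of $H_j$ with respect to $\zeta^j$. A node $(t,\zeta^1,\dots,\zeta^j)$ is *regular* if $J_1\cdots J_j\ne0$.

The real Jacobian of $H_1,\dots,H_j$ is block triangular, with determinant $|J_1\cdots J_j|^2$. So the regular nodes of depth $j$ form a curve on which $t$ is a local homeomorphism to $(0,1]$. Each connected component of this curve is the graph of a continuous semi-algebraic map on an interval.

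A *branch* is a component defined on all of $(0,1]$, and its name is its value at $t=1$. Distinct branches are disjoint. Deleting the last block of a branch gives a branch.

We call $\gamma$ *regular* if all nodes are regular for all $t\in(0,1]$. In that case there are exactly $D^{rj}$ nodes of depth $j$ for every $t$. They therefore form a covering of $(0,1]$. So every name belongs to a branch, and the branches identify the tree at time $t$ with the tree of names.

**Lemma 3.5.** *There is an exponential power of two $B$ with the following property. For some $(\gamma,c)$ with $\operatorname{Re}\gamma_j,\operatorname{Im}\gamma_j,c\in\{1,\dots,B\}$, the vector $\gamma$ is regular and only finitely many leaves $(t,\zeta)$ satisfy $F=c$.*

*Proof.* Fix $t$ and all $\gamma_l$ with $l\ne j$. There are finitely many nodes of depth $j-1$. By Lemma 2.7(1), only finitely many $\gamma_j$ make $J_j$ vanish at one of their children. So the pairs $(t,\gamma)$ that have an irregular node form a set of dimension at most $2\kappa-1$. The same bound holds for the irregular vectors $\gamma\in\mathbb C^\kappa=\mathbb R^{2\kappa}$.

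For fixed $\gamma$, the leaves $(t,\zeta)$ form a curve, so $F$ has only finitely many infinite fibers on it. Hence the bad pairs $(\gamma,c)$ form a set with empty interior.

This set is defined by a small formula, since a fiber of $F$ is infinite exactly when its $t$-coordinates contain an interval. By Theorem 2.2, it lies in the zero set of a nonzero polynomial of exponential degree. Take $B$ larger than this degree. ∎

### 3.4. The curve

For $t\in(0,1]$ and $\zeta\in\mathbb C^{r\kappa}$, put
$$\eta(t,\zeta)=\Bigl(t,\ F(t,\zeta),\ \frac{t}{1+|\zeta|^2},\ \frac{t\,\zeta}{1+|\zeta|^2}\Bigr).$$
This map is a homeomorphism onto its image, and its inverse is rational. Define the *switch*
$$\Gamma_\gamma=\{0\}\cup\{\eta(t,\zeta):(t,\zeta)\text{ is a regular leaf}\}.$$
Let $\alpha$ be the name of a leaf. We say that $(\gamma,\alpha)$ *conducts* if $\eta(1,\alpha)$ and $0$ lie in the same connected component of $\Gamma_\gamma$.

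The set $\Gamma_\gamma\setminus\{0\}$ has finitely many components. So $(\gamma,\alpha)$ conducts exactly when $0$ lies in the closure of the component containing $\eta(1,\alpha)$. Equivalently,
$$\alpha\text{ names a branch along which }F\to0\text{ as }t\to0^+.\tag{3.3}$$

We now build a series–parallel network whose edges are the pairs $(\gamma,\alpha)$, with $\gamma$ in the grid of Lemma 3.5. For each $\gamma$, every name receives an ordered pair of terminal vertices, as follows.

- The root receives a source and a sink, which are common to all $\gamma$.
- If a name has depth $j-1$ and $\operatorname{opt}_j=\min$, its children all inherit its two terminals.
- If $\operatorname{opt}_j=\max$, its $D^r$ children are placed in series between its terminals, in lexicographic order, using new intermediate vertices.

A name of depth $\kappa$ is an edge between its terminals. An inner name is said to conduct if some child conducts (for $\min$), or if all its children conduct (for $\max$). Conducting edges join the source to the sink exactly when the root conducts for some $\gamma$.

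**Proposition 3.6.** *Conducting edges join the source to the sink if and only if $\Phi$ is true.*

*Proof.* Suppose that $\Phi$ is true, and take a regular $\gamma$ in the grid. Along each branch, $F$ has a limit in $[0,\infty]$, and limits commute with finite minima and maxima. By (3.3) and descending induction, a name conducts exactly when the value of its node tends to $0$. So the root conducts, by Proposition 3.3.

Conversely, let $\gamma$ be any grid point, regular or not. We claim that every conducting name belongs to a branch whose value tends to $0$. For leaves this is (3.3).

At a $\min$ node, the branch of a conducting child truncates to a branch with the name of the parent. The value of the parent lies between $0$ and the value of that child.

At a $\max$ node, the $D^r$ children belong to disjoint branches. These all truncate to the unique branch with the name of the parent. By Lemma 2.7(1), they account for all children of that node at every $t$. So the value of the parent tends to $0$.

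If the root conducts, we obtain $V_\gamma(t)\to0$. Then $\Phi$ is true, by Proposition 3.3. ∎

**Proposition 3.7** (Polynomial time construction). *From $\Phi$ one can compute in polynomial time a quantifier-free description, in degree at most two, of a curve $X$, together with two points of $X$. These points lie in the same connected component if and only if $\Phi$ is true.*

*Proof.* Code the edges $e=(\gamma,\alpha)$ by bit strings, so that $\gamma$ and $\alpha$ are affine functions of the bits. Code the vertices by bit strings as well. An intermediate vertex is specified by $\gamma$, a name, and a position in the series. So the codes have polynomial length, and the two distinct end points $u(e),v(e)$ of an edge are computed by Boolean circuits of polynomial size.

Let $X$ be the union of the following sets:

1. the points $(0,v,0,0)$, for all bit strings $v$ of the length of a vertex code;
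2. the sets $\{(1,0,e)\}\times\Gamma_\gamma$, for all edges $e=(\gamma,\alpha)$;
3. for each such $e$, the segment from $(0,u(e),0,0)$ to $(1,0,e,\eta(1,\alpha))$, and the segment from $(0,v(e),0,0)$ to $(1,0,e,0)$.

Consider an interior point of a segment, with first coordinate $s\in(0,1)$. Dividing its second block by $1-s$ recovers the vertex, and dividing its third block by $s$ recovers the edge. Hence the interiors of the segments are disjoint.

So $X$ is a finite union of pieces that are closed in $X$ and meet only at the ends of segments. Two vertices therefore lie in the same component of $X$ exactly when conducting edges join them. Proposition 3.6 gives the stated equivalence.

The same decoding, together with the rational inverse of $\eta$, describes $X$ by a Boolean formula of polynomial size. Its atoms are sign conditions on rational functions given by straight-line programs, with the Boolean circuits written as polynomials in the bits. In each of the three cases the formula includes inequalities ensuring that the denominators are nonzero. Carrying numerators and denominators separately removes all divisions.

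Finally, adjoin one coordinate and one equation of degree at most two for each gate. This replaces $X$ by the graph of a polynomial map on $X$, which is homeomorphic to $X$. ∎

## 4. Proof of the main theorems

*Proof of Theorem 1.6.* Reduce to (3.1) and apply Proposition 3.7. ∎

*Proof of Theorem 1.5.* Given $x$, form the sentence (3.1) and the curve $X$ of Proposition 3.7. Using one new coordinate, attach to $X$ an arc that joins the two distinguished points and is otherwise disjoint from $X$. Call the result $X'$.

Then $b_0(X')=b_0(X)$ if $x\in L$, and $b_0(X')=b_0(X)-1$ otherwise. Let $C_x$ be the disjoint union of $X$, $X'$ and one point. Its number of components is odd exactly when $x\in L$.

Membership in $C_x$ is tested in polynomial time by evaluating its formula. The number $b_0(C_x)$ is the constant term of the Poincaré polynomial. ∎

For the other two theorems we use Toda's theorem in relativized form. The machines in its proof access the quantified predicate only by evaluating it.

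**Theorem 4.1** ([To]). *Fix quantifiers $Q_1,\dots,Q_\kappa$. There are polynomial time oracle Turing machines $\mathcal M$ and $\mathcal N$, the second nondeterministic, with the following property. For every $b$ and every predicate $A$ on $(\{0,1\}^b)^\kappa$, the machine $\mathcal M$ on input $1^b$ decides*
$$(Q_1\nu_1)\cdots(Q_\kappa\nu_\kappa)\ A(\nu_1,\dots,\nu_\kappa),$$
*given access to the function that counts the accepting paths of $\mathcal N^A$. In particular, $\mathbf{PH}^A\subset\mathbf P^{\mathbf{PP}^A}$ for every oracle $A$.*

*Proof of Theorem 1.7.* Two $\#\mathbf P_{\mathbb R}$ queries decide whether a grid point $(\gamma,c)$ is as in Lemma 3.5. One counts the irregular leaves, and the other counts the leaves with $F=c$. Hence the number of good grid points whose code has a given prefix is a $\#^2\mathbf P_{\mathbb R}$ function. Binary search finds a good point, which we now fix.

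Let $\mathcal E$ be the finite set consisting of the point $(1,0)$ and the leaves $(t,\zeta)$ with $F=c$. Let $(t_0,\zeta_0)$ be its lexicographically least element. On $(0,t_0)$, the function $F-c$ has constant sign along each branch. So the truth of $V_\gamma(t)<c$ does not change on this interval. By Proposition 3.3,
$$\Phi\text{ is true}\iff V_\gamma(t_0/2)<c.$$

At time $t_0/2$, number the children of each node $0,\dots,D^r-1$, in the lexicographic order of their real and imaginary parts. A sequence $\nu=(\nu_1,\dots,\nu_\kappa)$ of such numbers determines a leaf $\zeta(\nu)$. Let $A(\nu)$ say that $F<c$ at this leaf. Then $\Phi$ is equivalent to a quantified Boolean statement about $A$ with $\kappa$ blocks, in which $\min$ becomes $\exists$ and $\max$ becomes $\forall$.

Call $(t_0,\zeta_0,\zeta(\nu))$ the *certificate* of $\nu$. It exists and is unique, and $A(\nu)$ can be computed from it in polynomial time. A proposed certificate is checked by evaluating the equations and making $\kappa+1$ calls to $\#\mathbf P_{\mathbb R}$. One call verifies that no element of $\mathcal E$ precedes $(t_0,\zeta_0)$. The others verify that $\zeta^j$ has exactly $\nu_j$ predecessors among the solutions of $H_j$.

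Now count the tuples that consist of an accepting path of $\mathcal N^A$ and certificates for its successive queries, padded with zeros. These tuples are recognized in $\mathbf P_{\mathbb R}^{\#\mathbf P_{\mathbb R}}$. By uniqueness of certificates, their number is the number of accepting paths. So the oracle needed by $\mathcal M$ is a $\#^2\mathbf P_{\mathbb R}$ function. ∎

We turn to integer inputs. Consider an array of exponentially many Gaussian rationals, each of exponential bit length. It is *accessible at level $h$* if any specified bit of any specified entry can be computed in $\mathbf C_h\mathbf P$. We use two known facts.

- Bits of integers given by straight-line programs can be computed in a fixed level [ABKM]. By Kronecker substitution, the coefficients of a polynomial given by such a program are accessible at an absolute level.
- Division, iterated addition and iterated multiplication have uniform constant-depth threshold circuits [HAB]. On exponentially long inputs, each of them raises the level by an absolute constant. By Kronecker substitution, the same holds for exponential sums and products of polynomials of exponential degree in polynomially many variables. It also holds for evaluation and for extraction of coefficients.

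We call one such operation a *round*. The cost of a round does not depend on $\omega$.

The next lemma combines three earlier ideas: computing norms from power sums in constant depth [AW, AGS, Mei, OA], Newman's rational approximation [Ne], and Meiburg's use of such approximations to rank roots [Mei, §3].

**Lemma 4.2.** *Consider a system $x_i^D=q_i(x)$, $1\le i\le n$, with $\deg q_i<D$ and with $n$ and $D$ polynomial. Suppose that the $q_i$ have rational coefficients, and that their numerators and a common denominator are given by integer straight-line programs of polynomial length. Suppose also that the system has $N=D^n$ distinct complex solutions, and let $\Delta$ be exponential.*

*Then there are exponentially many seeds and an array, accessible at an absolute level, which for at least $9/10$ of the seeds lists all the solutions with error less than $2^{-\Delta}$.*

*Proof.* After multiplication by the common denominator, the coordinates of the solutions are algebraic integers of degree at most $N$. Their conjugates have exponentially bounded logarithmic size. Liouville's inequality therefore gives:

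> $(**)$ Let a polynomial be given by an integer straight-line program of polynomial length. Its nonzero values at pairs of solutions have modulus between $2^{-\Theta}$ and $2^{\Theta}$, with $\Theta$ exponential.

*Sums and products over the solutions.* Let $J$ be the Jacobian of the system. For a polynomial $a$, the global residue formula [CDS] says that $\sum_xa(x)$ is the coefficient of $(x_1\cdots x_n)^{-1}$ in
$$a\,J\prod_{i=1}^n\ \sum_{e=0}^{\deg a}q_i^e\,x_i^{-D(e+1)}.$$
The product $\prod_xa(x)$ is then obtained from the identity
$$\prod_x(1-z\,a(x))=\exp\Bigl(-\sum_{e\ge1}\frac{z^e}{e}\sum_xa(x)^e\Bigr),$$
with both series truncated at order $N$. Finally, $\sum_xa(x)/b(x)$ is the coefficient of $z$ in $\prod_x(b(x)+z\,a(x))$, divided by $\prod_xb(x)$. Each of these computations takes an absolute number of rounds, also when $a$ and $b$ contain further variables.

*Seeds.* A seed is a linear form $\ell$ whose coefficients have real and imaginary parts in $\{1,\dots,B'\}$, where $B'=10N^2$. Let $d$ be the difference of two distinct solutions. Let $\delta$ be the largest absolute value of a real or imaginary part of a coordinate of $d$.

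When one suitable parameter of the seed varies, $\operatorname{Re}\ell(d)$ runs through an arithmetic progression with step $\delta$. So $|\operatorname{Re}\ell(d)|<\delta/2$ for at most a fraction $1/B'$ of the seeds. Moreover $|\ell(d)|\le2nB'\delta$. Hence at least $9/10$ of the seeds satisfy
$$|\operatorname{Re}\ell(d)|\ge\theta\,|\ell(d)|>0\quad\text{for all }d,\qquad\theta=\frac1{4nB'}.$$
Fix such a seed, and number the solutions $0,\dots,N-1$ by increasing $\operatorname{Re}\ell$.

*Ranks.* Choose $\Theta$ as in $(**)$ for the values $\ell(d)$, and put
$$P(z)=\prod_{i=-\Theta}^{\Theta}(z+2^i)^M,\qquad u(z)=\frac{P(z)}{P(z)+P(-z)}.$$
Suppose that $\operatorname{Re}z\ge\theta|z|$ and $2^{-\Theta}\le|z|\le2^\Theta$. Every ratio $|2^i-z|/|2^i+z|$ is at most $1$. When $2^i\le|z|\le2^{i+1}$, its square is at most $1-\theta/2$. Thus
$$|P(-z)/P(z)|\le\epsilon:=(1-\theta/2)^{M/2}.$$
Also $u(z)+u(-z)=1$ and $u(0)=1/2$. For $\epsilon\le1/2$, it follows that at a solution $x$ the quantity
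$$\lambda(x)=-\tfrac12+\sum_{x'}u\bigl(\ell(x)-\ell(x')\bigr)$$
is within $2N\epsilon$ of the number assigned to $x$.

Let $\delta_\nu$ be the Lagrange polynomial on $\{0,\dots,N-1\}$ that equals $1$ at $\nu$. The solutions, and the derivatives of $\delta_\nu$ near these nodes, have exponentially bounded logarithmic size. So for a sufficiently large exponential $M$, the vector
$$\sum_x\delta_\nu(\lambda(x))\,x$$
is within $2^{-\Delta}$ of solution number $\nu$.

To compute this vector, first sum over $x'$ with $\ell(x)$ replaced by an indeterminate. This expresses $\lambda$ as a quotient of polynomials whose denominator is nonzero at the solutions. Then sum over $x$. The total number of rounds is an absolute constant. For the other seeds, any division by zero is given the value zero. ∎

*Proof of Theorem 1.8.* Use the polynomial game of Remark 3.4. Choose $D$ at least as large as the total degree of every $R_j$ after substitution of the earlier moves. Let $\gamma$ range over $\{1,\dots,B\}^\kappa$, for an exponential $B$ to be chosen below.

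The condition $V_\gamma(t)<1$ is a small formula in $t$ with integer coefficients. By Theorem 2.2 and Cauchy's root bound, its truth value is constant on $(0,t_*]$, where $t_*=2^{-2^{m^c}}$ for a suitable $c$. By Proposition 3.3, $\Phi$ is equivalent to $V_\gamma(t_*)<1$.

Introduce a second copy $\xi^j$ of each block $\zeta^j$. Impose $H_j$ on both $\zeta^j$ and $\xi^j$, with each earlier real part $\operatorname{Re}\zeta^l$ replaced by $(\zeta^l+\xi^l)/2$. At $t=t_*$ this is a single system of the shape in Lemma 4.2, in $n=2r\kappa$ variables. Its solutions with $\xi=\bar\zeta$ are exactly the leaves of the tree before any children are discarded.

The determinant of multiplication by the Jacobian is a polynomial in $\gamma$. It has exponential degree, with a bound independent of $t_*$, and it is nonzero at $\gamma=0$. So we can choose $B$ such that the system has $D^n$ distinct solutions for at least $9/10$ of the vectors $\gamma$.

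For such a $\gamma$ and a good seed, Lemma 4.2 assigns each solution an index of polynomial length. By $(**)$, a sufficiently large exponential precision $\Delta$ decides the following properties of the indexed solutions:

- whether $\xi=\bar\zeta$ (the conjugate of a solution is again a solution);
- whether two solutions agree in their first $j-1$ blocks;
- whether the $j$-th move is discarded;
- whether $F<1$.

These predicates thus lie in $\mathbf C_{h_0}\mathbf P$ for an absolute constant $h_0$.

Every node extends to a leaf of the undiscarded tree. So $V_\gamma(t_*)<1$ can be expressed with $\kappa$ quantifiers over indices. The $j$-th quantifier ranges over the solutions with $\xi=\bar\zeta$ that agree with the previous choice in the first $j-1$ blocks and whose $j$-th move is not discarded.

By Theorem 4.1, the truth of this Boolean statement is decided in $\mathbf C_{h_0+2}\mathbf P$, whatever the value of $\kappa$. It agrees with $\Phi$ for more than half of the pairs consisting of $\gamma$ and a seed. A majority vote gives the theorem with $h=h_0+3$. ∎
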